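# Beating the random assignment on bounded-occurrence CSPs: the exponent is 2/3

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how far an efficient algorithm can beat a random assignment on a constraint satisfaction problem (CSP) in which each variable occurs in at most $D$ constraints. Suppose a random assignment satisfies a $\mu$ fraction of the constraints and the optimum is $\mu+\Omega(1)$. Håstad (2000) achieved $\mu+\Omega(1/D)$, and Trevisan (2001) showed that it is hard to exceed $\mu+O(1/\sqrt D)$. Barak et al. (2015) matched Trevisan's bound for parity constraints of odd arity and for triangle-free instances.

Our main result determines the answer for general instances, and it is neither of these two bounds:

- For every fixed arity and domain, we give a polynomial-time algorithm that achieves $\mu+\Omega(D^{-2/3})$.
- Already for Boolean constraints of arity four, we show that it is NP-hard to exceed $\mu+O(D^{-2/3})$.

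For $k\ge7$, the best approximation ratio for Max-E$k$SAT with $D$ occurrences is $1-2^{-k}+\Theta(D^{-2/3})$. Arity three behaves differently: there we achieve $\mu+\widetilde\Omega(1/\sqrt D)$, which closes the gap for Max-E3SAT up to a polylogarithmic factor.

Our algorithms rest on a one-sided version of the Dinur–Friedgut–Kindler–O'Donnell argument. It uses negative noise rates, as in recent work of Bao, De, Nadimpalli, Servedio and White on sparsity testing.

## 1 Introduction

For many CSPs, including Max-E3SAT, it is NP-hard to beat a random assignment by any constant, even on nearly satisfiable instances [Hås01]. The hard instances have variables that occur in very many constraints. This is unavoidable: Håstad [Hås00] showed that once occurrences are bounded, every CSP has a nontrivial approximation algorithm. The basic quantitative question is how quickly the achievable gain decays with the occurrence bound $D$.

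**Background: Between $1/D$ and $1/\sqrt D$.** Håstad's algorithm gains $\Omega(1/D)$. Trevisan [Tre01] proved that, unless $\mathrm{NP}=\mathrm{RP}$, Max-E3SAT with $D$ occurrences cannot be approximated better than $7/8+O(1/\sqrt D)$.

A quantum algorithm for Max-3XOR by Farhi, Goldstone and Gutmann [FGG14] renewed interest in this gap. Barak et al. [BMO+15] then obtained a classical gain of $\Omega(1/\sqrt D)$ for Max-$k$XOR with $k$ odd, and for triangle-free instances of any Boolean CSP. For general instances we know of no improvement on the order $1/D$, even for Max-E3SAT.

**This work: One-sided large values of polynomials.** The gain of an assignment is a low-degree polynomial $f$ of mean zero. Dinur, Friedgut, Kindler and O'Donnell [DFKO07] showed that such a polynomial takes large values if it is spread over many variables. Their proof aligns the input with the linear part of a random restriction, applies noise, and views the result as a univariate polynomial in the noise rate. Bao, De, Nadimpalli, Servedio and White [BDNSW25] extended this argument to finitely supported product distributions in order to test sparsity. Their key step is to let the noise rate be *negative* as well as positive.

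These results make $|f|$ large, whereas we need $f$ itself to be large. Two examples show the difference.

**Example #1:** For Max-Cut on a clique with $D+1$ vertices, $f$ is proportional to $D+1-(\sum_i x_i)^2$. It can be very negative, but the best gain is $O(1/D)$. So a promise on the optimum is necessary. The same obstruction occurs in higher arity, if each $x_i$ is replaced by a monomial on its own variables.

**Example #2:** Impose $x_ax_bx_cx_d=-1$ on all quadruples of $t$ variables. Then $D=\Theta(t^3)$, and $f$ is essentially the negative of a fourth power. The best gain is $\Theta(t^{-2})=\Theta(D^{-2/3})$.

Roughly speaking, we show that these are the only obstructions. Semidefinite programming handles the first, while the second can hide an NP-hard problem.

**Other related work.** Guruswami and Zhou [GZ12] studied bounded-occurrence ordering CSPs. Extremal bounds on hypergraph cuts above the average appear in [CFKS19, RT25, JP25]. Our use of negatively correlated Gaussians is related to the semidefinite arguments in the last two papers; in particular, Janzer and Portier also round with an error that is quadratic in the correlations. Rounding by clipping Gaussians follows Charikar and Wirth [CW04].

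### 1.1 Our results and techniques

A *$(k,q,D)$-instance* is a list of constraints on variables with values in $[q]$. Each constraint is an arbitrary predicate on at most $k$ variables. Each variable occurs in at most $D$ constraints, counting repetitions. We write $\mu$ for the expected fraction of constraints satisfied by a uniform assignment, and $\mathrm{OPT}$ for the largest satisfiable fraction. Throughout, $D\ge2$.

#### 1.1.1 First result: Arity three

**Theorem 1 (Arity three).** *For all $q$ and $\varepsilon>0$ there are $c>0$ and a randomized polynomial-time algorithm with the following guarantee. Given a $(3,q,D)$-instance with $\mathrm{OPT}\ge\mu+\varepsilon$, with high probability it finds an assignment of value at least $\mu+c/(\sqrt D\log^4D)$.*

With [Tre01], this places the approximation threshold of Max-E3SAT with $D$ occurrences at $7/8+\widetilde\Theta(1/\sqrt D)$.

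**Techniques for Theorem 1.** Aligning variables with the cubic part of $f$ correlates them, and the quadratic part may penalize these correlations. We split the cubic part according to the size $\kappa$ of the correlations it creates. At scale $\kappa$, we can multiply the gain by $\kappa$ by also correlating the other variables. A second, negatively correlated assignment then cancels the quadratic penalty, at a cost of the same factor $\kappa$.

#### 1.1.2 Main result: A sharp bound for all larger arities

**Theorem 2 (Lower bound).** *For every sufficiently large constant $D$, the following problems are NP-hard.*

1. *Distinguishing $(4,2,D)$-instances with $\mathrm{OPT}\ge\mu+1/4$ from those with $\mathrm{OPT}\le\mu+O(D^{-2/3})$.*
2. *For fixed $k\ge7$ and $\delta>0$, distinguishing E$k$SAT formulas with $D$ occurrences and $\mathrm{OPT}\ge1-\delta$ from those with $\mathrm{OPT}\le1-2^{-k}+O_k(D^{-2/3})$.*

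**Theorem 3 (Upper bound).** *For all $k,q$ and $\varepsilon>0$ there are $c>0$ and a randomized polynomial-time algorithm with the following guarantee. Given a $(k,q,D)$-instance with $\mathrm{OPT}\ge\mu+\varepsilon$, with high probability it finds an assignment of value at least $\mu+cD^{-2/3}$.*

On an E$k$SAT formula with $\mathrm{OPT}\le1-2^{-k-1}$, a random assignment already beats the ratio $1-2^{-k}$ by a constant. So for $k\ge7$, Theorems 2 and 3 give the threshold $1-2^{-k}+\Theta_k(D^{-2/3})$, unless $\mathrm{NP}\subseteq\mathrm{BPP}$. For Max-E$k$SAT with $k\in\{4,5,6\}$ the algorithm applies, but we do not prove matching hardness for the approximation ratio.

**Proof overview of Theorem 2.** We build a sparse quartic form that is large somewhere in the YES case and essentially nonpositive in the NO case. We then replace each variable by the average of $t$ new variables, as in Example #2.

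**Proof overview of Theorem 3.** Start from a random point and move each coordinate by about $\eta$ in the direction that increases $f$. Per constraint, the first-order gain is about $\eta/\sqrt D$. We choose the rate of the move at random, on both sides of zero, so that the third-order term cancels. Higher-order terms cost $O(\eta^4)$. Balancing gives $\eta=D^{-1/6}$ and a gain of $D^{-2/3}$.

The work lies in the second-order term. We show that almost every monomial is of one of three types. For the first type, the second-order term is harmless. For the second, the monomial is a product of two frequently occurring factors, as in Example #1, and we use the promise. For the third, a random restriction reduces the problem to the techniques of Theorem 1.

## 2 Preliminaries

### 2.1 Notation

For a multilinear polynomial $g=\sum_S\hat g(S)x^S$, we write $g_j$ for its degree-$j$ part. A *term* is a set $S$ with $\hat g(S)\ne0$. The *weight* of a family of terms is the sum of $|\hat g(S)|$ over the family. For a symmetric matrix $\Sigma$, let $g_2[\Sigma]=\sum_{u<v}\hat g(\{u,v\})\Sigma_{uv}$. The function $\operatorname{clip}$ truncates each coordinate to $[-1,1]$.

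A *slice* of a tensor is obtained by fixing one index. A *fiber* of an order-three tensor is obtained by fixing two. Their norms are Euclidean. For a nonempty proper set $G$ of positions, the *flattening along $G$* is the matrix whose rows are indexed by the positions in $G$ and whose columns are indexed by the rest. Its norm is the operator norm.

### 2.2 From constraints to polynomials

Let $N_\rho(a)$ be the distribution on $[q]$ that gives $b$ probability $\rho\mathbf 1[a=b]+(1-\rho)/q$. As in [BDNSW25], this is a valid distribution for slightly negative $\rho$; we use $|\rho|\le1/q$.

Introduce real variables $x_{v,a}\in[-1,1]$. Draw the value of each CSP variable $v$ independently from $\frac1q\sum_aN_{x_{v,a}/q}(a)$. The expected number of satisfied constraints is a multilinear polynomial $P(x)$ of degree at most $k$. The point $x=0$ gives the uniform assignment. Formally substituting $x_{v,a}=q^2\mathbf 1[a=a_v]$ gives the value of the assignment $(a_v)_v$.

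The polynomial $f=q^{3k}(P-P(0))$ has integer coefficients, and each constraint contributes $O_{k,q}(1)$ to its weight. After changing parameters by constant factors, we are therefore in the following situation.

**Setup.** *The polynomial $f:\mathbb R^n\to\mathbb R$ is multilinear, has degree at most $k$ and integer coefficients, and satisfies $f(0)=0$. Its weight is at most $m$, and the terms containing any one variable have weight at most $D$. Some unknown $x^*\in[-L,L]^n$, where $L\ge1$, satisfies $f(x^*)\ge\varepsilon m$.*

The letters $c,C$ denote positive constants that depend only on $k,L,\varepsilon$ and may change from line to line.

Our proofs construct explicit random points $x\in[-1,1]^n$, each of which can be sampled in polynomial time. For a polynomial $g$, let $A(g)$ be the largest value of $\mathbb E g(x)-g(0)$ over the points constructed for $g$, including $x=0$. There are $O(\log D)$ such points, and the algorithm samples all of them and keeps the best. We ignore the exponentially small errors from finite precision.

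It suffices to bound $A(f)$ from below. Indeed, $f\le m$ on $[-1,1]^n$, so a point with expected value $\gamma m$ has value at least $\gamma m/2$ with probability at least $\gamma/2$. Repetition gives high probability. The method of conditional expectations then turns the point into an assignment.

### 2.3 Tools from hypercontractivity

For polynomials of bounded degree in independent signs or Gaussians, all $L_p$ norms with $1\le p<\infty$ are equivalent. Those of degree two have exponential tails [O'D14, Chapters 9 and 11]. We use two consequences.

**Fact 4 (Clipping).** *Let $\xi_1,\dots,\xi_j$, with $j\le k$, be such polynomials with $\|\xi_i\|_2\le\tau=O(1)$. Let $\theta,b_1,\dots,b_j$ be random variables in $[-1,1]$. Replacing each $\xi_i$ by $\operatorname{clip}(\xi_i)$ changes $\mathbb E\prod_i(b_i+\theta\xi_i)$ by $O(\tau^4)$. If the $\xi_i$ have degree at most two, the change is $O(e^{-c/\tau})$.*

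*Proof.* The products agree unless some $|\xi_i|>1$. This event has probability $O(\tau^8)$, and $O(e^{-c/\tau})$ in degree two. Apply Cauchy–Schwarz. ∎

**Fact 5 (Quadratic forms).** *Let $B$ be a multilinear quadratic form of weight $O(m)$. Suppose $B(\varphi^*)=\Omega(m)$ at some point with coordinates $O(1)$. Then we can efficiently sample a symmetric random vector $\varphi$, with coordinates in $[-1,1]$, such that $\mathbb EB(\varphi)=\Omega(m)$.*

*Proof.* Semidefinite programming finds $\Sigma\succeq0$ with diagonal at most one and $B[\Sigma]=\Omega(m)$. Take $\varphi=\operatorname{clip}(a\xi)$ with $\xi\sim N(0,\Sigma)$. By Fact 4, $\mathbb EB(\varphi)=a^2B[\Sigma]-O(a^4m)$. Choose $a$ to be a small constant. ∎

## 3 Structural results

In this section, $g$ is any multilinear polynomial of degree at most $k$ and weight at most $m$. We set
$$\eta=D^{-1/6}.$$

### 3.1 The principal lemma

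A *test array* $Y$ assigns a real number $Y_a$ to each tuple $a$ of between $1$ and $k$ distinct variables. We view its restriction to each length as a tensor that vanishes on tuples with a repeated index. We also identify a tuple with its underlying set, and write $\langle g,Y\rangle=\sum_a\hat g(a)Y_a$.

A *contraction* of two tensors is formed as follows. Pair one or more positions of the first with positions of the second, leaving at least one *free* position in each. Sum the product over the paired indices. Finally, set entries with a repeated index to zero.

**Lemma 6.** *Suppose each slice of $Y$ at the first position has norm at most $\tau=O(1)$. Then there is a random point $x$ such that*
$$3\big(\mathbb Eg(x)-g(0)\big)=\langle g,Y\rangle+\frac12\sum_{a\cap b=\emptyset}\hat g(a\cup b)Y_aY_b+\sum_Zc_Z\langle g,Z\rangle+O(\tau^4m).\tag{1}$$
*Here $Z$ ranges over the $O(1)$ contractions of two tensors of $Y$ in which both first positions are free, and $0\le c_Z\le4^k$.*

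*Proof.* Let $y\in\{\pm1\}^n$ be uniform, and put
$$z_v=\sum_{a:\,a_1=v}2^{|a|}\,Y_a\,y^{a\setminus v}.$$
Then $\|z_v\|_2=O(\tau)$. Independently of $y$, let the rate $\theta$ be $1/2$ with probability $8/9$ and $-1$ with probability $1/9$. Thus
$$\mathbb E\theta=\mathbb E\theta^2=1/3,\qquad\mathbb E\theta^3=0.$$
Set $x_v=(y_v+\theta\operatorname{clip}(z_v))/2$.

By Fact 4, we may remove the clipping at a cost of $O(\tau^4m)$. Now expand in powers of $\theta$. The constant term has expectation $g(0)$, the cubic term has expectation zero, and the higher terms contribute $O(\tau^4m)$. The expected coefficient of $\theta$ is
$$\sum_S2^{-|S|}\hat g(S)\sum_{v\in S}\mathbb E[y^{S\setminus v}z_v]=\langle g,Y\rangle.$$

For distinct $u,v\in S$, tuples $a,b$ with $a_1=u$ and $b_1=v$ contribute to $\mathbb E[y^{S\setminus\{u,v\}}z_uz_v]$ exactly when $u\notin b$, $v\notin a$ and $S=a\triangle b$. So the expected coefficient of $\theta^2$ is
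$$\frac12\sum_{a_1\notin b,\ b_1\notin a}4^{|a\cap b|}\,\hat g(a\triangle b)Y_aY_b.$$
Grouping the pairs according to which of their positions coincide gives (1). ∎

### 3.2 Controlling contractions

For a tensor $Y$, define
$$\|Y\|_*=\max\big\{\eta^{-2}\cdot\text{largest absolute entry},\ \ \eta^{-1}\cdot\text{largest slice norm},\ \ \text{largest flattening norm}\big\}.$$
Let $M(g)$ be the maximum of $\langle g,Y\rangle$ over test arrays of a single order with $\|Y\|_*\le1$. This maximum is a convex program of polynomial size for each order. The next lemma says that the norm is stable under contraction.

**Lemma 7.** *Let $Z$ be a contraction of $Y$ and $Y'$ with free positions $F$ and $F'$. Suppose all slices of $Y$ and $Y'$ have norm at most $\alpha\eta$. Suppose also that their flattenings along nonempty subsets of $F$ and $F'$, respectively, have norm at most $\alpha$. Then $\|Z\|_*\le C\alpha^2$.*

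*Proof.* First consider $Z$ before entries with repeated indices are removed. Each entry is an inner product of two vectors contained in slices, so it is at most $\alpha^2\eta^2$ in absolute value. Each slice is a slice of one tensor multiplied by a flattening of the other, so it has norm at most $\alpha^2\eta$.

Consider a flattening along $G\cup G'$, where $G\subseteq F$ and $G'\subseteq F'$. Either $G$ and $F'\setminus G'$ are both nonempty, or $G'$ and $F\setminus G$ are both nonempty. By symmetry, assume the former. The flattening is then a composition of two maps, each tensored with an identity:

- $Y'$, viewed as a map from $F'\setminus G'$ to its other positions;
- $Y$, viewed as a map from its positions outside $G$ to $G$.

Its norm is therefore at most $\alpha^2$.

Finally, let $j$ be the order of $Z$. The indicator that $a_1,\dots,a_j$ are distinct equals $j^j\,\mathbb E\prod_i\mathbf 1[a_i\in U_i]$, where $U_1,\dots,U_j$ is a uniformly random partition of the variables. For each partition, the product selects a submatrix of any flattening. Hence removing repeated indices costs a factor of at most $j^j$. ∎

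**Lemma 8.** *For every sufficiently small constant $\delta>0$,*
$$M(g)\le C\big(A(g)/\delta+\delta\eta^4m\big),$$
*where $C$ does not depend on $\delta$.*

*Proof.* Let $Y$ attain $M(g)$, and apply Lemma 6 to $\delta Y$. The sum over disjoint pairs is $O(\delta^2\eta^4m)$. By Lemma 7, each contraction contributes $O(\delta^2M(g))$; those of order greater than $k$ contribute zero. Thus
$$3A(g)\ge\delta M(g)-C\delta^2M(g)-C\delta^2\eta^4m,$$
and the claim follows. ∎

### 3.3 Tensors of order three

Partition the variables of $g$ into $V_1,V_2,V_3$. Let $T$ be the tensor of coefficients $\hat g(\{u,v,w\})$ on $V_1\times V_2\times V_3$. Let $W$ be another tensor on this set, in which every slice has both $\ell_1$ norm and squared Euclidean norm at most $D$.

Write $W_{(i)}$ for the flattening along position $i$, and put $\rho_i=W_{(i)}W_{(i)}^\top/D$. The diagonal entries of $\rho_i$ are at most one. Every row and column of $W_{(i)}$ has $\ell_1$ norm at most $D$, so $\|\rho_i\|\le D$.

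Let $Q_i$ be a spectral projector of $\rho_i$ for each $i$, and let $W'=(Q_1\otimes Q_2\otimes Q_3)W$. Then
$$W'_{(i)}W_{(i)}'^{\top}/D\ \preceq\ Q_i\rho_i\ \preceq\ \rho_i.\tag{2}$$
For $\kappa\ge1$, call $W'$ a *$\kappa$-piece* if two of the projectors have diagonal entries at most $1/\kappa$ and the remaining one satisfies $Q_i\rho_i\preceq2\kappa I$.

For $\kappa>1$, let $\Pi_i^\kappa$ project onto the eigenvalues of $\rho_i$ that are at least $\kappa$, and let $\Pi_i^1=I$. The diagonal entries of $\Pi_i^\kappa$ are at most $1/\kappa$. Put $W^\kappa=(\Pi_1^\kappa\otimes\Pi_2^\kappa\otimes\Pi_3^\kappa)W$, so that $W^1=W$ and $W^\kappa=0$ for $\kappa>D$. Changing one projector at a time shows that
$$W^\kappa-W^{2\kappa}\text{ is a sum of three $\kappa$-pieces.}\tag{3}$$

**Lemma 9.** *For each $\kappa$-piece $W'$ there is a mean-zero random vector $\xi$ whose coordinates are Gaussian polynomials of degree at most two, whose covariance $\Sigma$ satisfies $\Sigma_{vv}\le1$ and $\Sigma\preceq2\kappa I$, and for which*
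$$\mathbb Eg_3(\xi)=\kappa\langle T,W'\rangle/\sqrt D.$$

*Proof.* Say $Q_1$ and $Q_2$ have small diagonals. On $V_1$ and $V_2$, take independent vectors $\xi^{(i)}\sim N(0,\kappa Q_i)$. On $V_3$, take
$$\xi^{(3)}=W'(\xi^{(1)},\xi^{(2)},\cdot)/(\kappa\sqrt D).$$
The covariance of $\xi^{(3)}$ is the left side of (2) for $i=3$.

Negating any two blocks preserves the distribution of $\xi$. Hence the blocks are uncorrelated, which gives the bounds on $\Sigma$. For the same reason, a third moment vanishes unless it has one index in each block. In that case it equals $\kappa W'_{uvw}/\sqrt D$. ∎

## 4 Proof of Theorem 1: Arity three

Let $f$ be as in the Setup, with $k=3$. We may assume that $D$ exceeds a large constant.

Suppose first that $f_3$ has weight at most $\varepsilon m/(3L^3)$. Then $f_1(x^*)$ or $f_2(x^*)$ is at least $\varepsilon m/3$. In the first case, $x_v=a\operatorname{sgn}\hat f(\{v\})$ has value at least $cam-a^2m$, which is $\Omega(m)$ for a small constant $a$. In the second case, Fact 5 gives expected value $\Omega(m)$, since the odd parts of $f$ vanish in expectation.

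Otherwise, the method of conditional expectations finds a partition for which $T$ has $\ell_1$ norm at least $cm$. Put $W=\operatorname{sgn}T$. By (3), some $\kappa$-piece satisfies $\langle T,W'\rangle\ge cm/\log D$.

Take $\xi$ from Lemma 9, and let $\xi'\sim N(0,I-\Sigma/(2\kappa))$. For $a=c/\log D$ with $c$ small, Fact 4 gives
$$\mathbb Ef(\operatorname{clip}(a\xi))=a^2f_2[\Sigma]+a^3\kappa\langle T,W'\rangle/\sqrt D+O(m/D),$$
$$\mathbb Ef(\operatorname{clip}(a\xi'))=-a^2f_2[\Sigma]/(2\kappa)+O(m/D).$$
Add $2\kappa$ times the second equation to the first, and divide by $1+2\kappa$. This yields
$$A(f)\ge\frac{cm}{\sqrt D\log^4D}-O(m/D),$$
which proves the theorem. ∎

## 5 Proof of Theorem 2: The lower bound

We use Håstad's theorem [Hås01]. Consider systems of equations $\prod_{i=1}^4X_{v_i}=\sigma$ over $\{\pm1\}$, each on four distinct variables. For every $\delta>0$, it is NP-hard to distinguish systems with optimum at least $1-\delta$ (YES) from those with optimum at most $1/2+\delta$ (NO).

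Fix a prime $t\ge7$. We may assume $\delta\le t^{-2}$.

### 5.1 The test

We first reduce degrees with expanders, following [PY91]. A *slot* is a pair $(E,i)$, where $E$ is an equation and $i\in[4]$. On the slots occupied by each variable, place a $d$-regular multigraph whose nontrivial normalized eigenvalues are at most $\lambda$ in absolute value. Choose the absolute constants $\lambda$ and $d$ so that $16\sqrt{2\lambda}\le1/4$.

Let $P$ be the resulting random-walk operator on slots. Let $J$ average over the slots of each variable. With norms taken under the uniform measure on slots, Riesz–Thorin interpolation gives $\|P-J\|_{4\to4}\le\sqrt{2\lambda}$.

For each slot $s$ and each $b\in\mathbb F_t$, create a Boolean variable $x_{s,b}$. A *test* consists of:

- an equation $E$, with right side $\sigma_E$;
- a neighbor $s_i$ of each slot $(E,i)$;
- a position $j\in[4]$;
- a polynomial $p$ of degree at most three over $\mathbb F_t$.

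Let $u_i=x_{s_j,p(i)}$ for $i\in[4]$. Let $w_1,w_2,w_3$ be the variables of the other three slots at indices $p(5),p(6),p(7)$. The *cost* of the test is
$$r=\tfrac14\big(3+u_1u_2u_3u_4-\sigma_Ew_1w_2w_3(u_1+u_2+u_3+u_4)\big).$$
If $\prod_iu_i=1$ then $\sum_iu_i\in\{0,\pm4\}$, and otherwise $\sum_iu_i=\pm2$. Hence $r\in\{0,1,2\}$. Each variable occurs in at most $16d^4t^3$ tests.

### 5.2 Analysis of the test

Let $R(x)$ be the average cost of a test, and let $Y(s)$ be the average of $x_{s,b}$ over $b$. Any four of $p(1),\dots,p(7)$ are independent and uniform. Therefore
$$R(x)=\frac34+\frac14\|Y\|_4^4-\mathbb E_E\Big[\sigma_E\prod_{i=1}^4(PY)(E,i)\Big].$$
For uniform $x$, the last term has mean zero and $\mathbb EY(s)^4\le3/t^2$. So the mean cost $\bar R$ lies between $\frac34$ and $\frac34(1+t^{-2})$.

In the YES case, give each new variable the value of the original variable it represents. Tests of satisfied equations then cost zero, so $R(x)\le2\delta$.

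In the NO case, multilinearity gives $\mathbb E_E[\sigma_E\prod_i(JY)(E,i)]\le2\delta$. For any functions $F_i$ on slots, Hölder's inequality gives
$$\mathbb E_E\prod_i|F_i(E,i)|\le4\prod_i\|F_i\|_4.$$
Replacing $JY$ by $PY$ one position at a time therefore changes the expectation by at most $16\sqrt{2\lambda}\,\|Y\|_4^4\le\frac14\|Y\|_4^4$. It follows that $R(x)\ge\frac34-2\delta$ for every $x$.

### 5.3 The constraints

For part 1, replace each test by five constraints: $u_iw_1w_2w_3=\sigma_E$ for each $i\in[4]$, and $u_1u_2u_3u_4=-1$. Exactly $4-2r$ of them hold. Thus $\mu=(4-2\bar R)/5\le1/2$. The optimum is at least $4/5-\delta$ in the YES case, and at most $\mu+O(t^{-2})$ in the NO case.

For part 2, add private variables to each test until it involves exactly $k$ distinct variables. For each of their $2^k$ assignments, include $r$ copies of the clause that is falsified by that assignment, where $r$ is its cost. An assignment $x$ then falsifies exactly a $2^{-k}R(x)/\bar R$ fraction of all clauses. This fraction can be made at most $\delta$ in the YES case. It is always at least $2^{-k}(1-O(t^{-2}))$ in the NO case.

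In both constructions, each variable occurs $O_k(t^3)$ times. Choosing a prime $t=\Theta_k(D^{1/3})$ completes the proof. ∎

## 6 Proof of Theorem 3: The upper bound

Let $f$ be as in the Setup. We must show that $A(f)\ge c\eta^4m$. Suppose instead that $A(f)\le\gamma\eta^4m$, where $\gamma$ is a small constant that we choose last. Lemma 8, with $\delta=\sqrt\gamma$, then gives
$$M(f)\le C\sqrt\gamma\,\eta^4m.\tag{4}$$

### 6.1 Classifying the terms

For a nonempty set $I$ of variables, let $d(I)$ be the weight of the terms that contain $I$. Put
$$\varepsilon'=\frac{\varepsilon}{6(2L)^k},\qquad K=\frac{k^24^k}{\varepsilon'},\qquad\Delta=K^{1/3}D^{2/3}.$$
Call $I$ a *core* if $d(I)>\Delta$.

A *cut* of a term $S$ is an unordered partition of $S$ into nonempty sets $I,J$. The cut is *heavy* if $d(I)d(J)>\Delta^2\hat f(S)^2$. The term $S$ is *typical* if
$$d(\{v,w\})\,d(I)\,d(J)\le\Delta^3\hat f(S)^2$$
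for each of its cuts and all $v\in I$, $w\in J$. From these definitions we obtain:

> $(\star)$ If $v,w$ lie on opposite sides of a heavy cut of a typical term, then $d(\{v,w\})<\Delta$.

**Claim 10.** *The atypical terms have weight at most $\varepsilon'm$.*

*Proof.* An atypical term has a witness $(v,w,I,J)$ with $|\hat f(S)|\le\hat f(S)^2<d(\{v,w\})d(I)d(J)/\Delta^3$. The witness determines $S$. Since $\sum_{I\ni v}d(I)\le2^kD$, the total weight is at most
$$\Delta^{-3}(2^kD)^2\sum_{v\ne w}d(\{v,w\})\le k^24^km/K.\qquad∎$$

We divide the typical terms into three types.

- **Type I:** there is no heavy cut, or there is exactly one and some side of it is not a core.
- **Type II:** there is exactly one heavy cut, and both of its sides are cores.
- **Type III:** there are at least two heavy cuts.

The next two subsections reach a contradiction if Type I or Type III has weight at least $\varepsilon'm$. Neither uses $x^*$. The last subsection treats the remaining case.

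### 6.2 Many terms of Type I

Write each Type I term as a tuple. If it has a heavy cut, list a non-core side first and let $R$ be the positions of that side. Otherwise, let $R$ be the set of all positions. Keep a family of weight at least $cm$ in which the length and the set $R$ are fixed.

Put $Y_a=\beta\operatorname{sgn}\hat f(a)$ on this family and $Y_a=0$ elsewhere, where $\beta=\delta\eta^4$ and $\delta$ is a small constant. Then $\langle f,Y\rangle\ge c\beta m$, and every slice has norm at most $\beta\sqrt D=\delta\eta$.

Consider a flattening along a cut that is not heavy. Its nonzero entry for a term $S=I\cup J$ has absolute value
$$\beta\le\beta\Delta\,\frac{|\hat f(S)|}{\sqrt{d(I)d(J)}}.$$
The numbers $|\hat f(S)|$ sum to at most $d(I)$ in row $I$, and to at most $d(J)$ in column $J$. By Schur's test, the flattening has norm at most $\beta\Delta=O(\delta)$.

Now apply Lemma 6. The sum over disjoint pairs is $O(\beta^2m)$. For a contraction $Z$ with free positions $F,F'\ni1$, there are two cases.

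*Both $F$ and $F'$ are proper subsets of $R$.* No subset of either is a side of the heavy cut. Lemma 7 therefore gives $|\langle f,Z\rangle|\le C\delta^2M(f)$.

*One of them, say $F$, is not a proper subset of $R$.* Then a heavy cut exists, and $F$ either equals its non-core side or meets both of its sides. Using $(\star)$ in the latter case, at most $\Delta$ tuples of the family have any given entries on $F$. So every entry of $Z$ is at most $\beta^2\Delta$ in absolute value, and $|\langle f,Z\rangle|\le C\delta^2\eta^4m$.

Combining these bounds with (4) gives $3A(f)\ge(c\delta-C\delta^2)\eta^4m$. This is a contradiction when $\delta$, and then $\gamma$, are small enough.

### 6.3 Many terms of Type III

We need a version of the argument of Section 4 that tolerates terms of higher degree.

**Lemma 11.** *Let $g,T,W$ be as in Section 3.3, and suppose that every fiber of $W$ has squared norm at most $\Delta$. Then for every $H>1$,*
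$$\langle T,W\rangle\le CH^2D^{2/3}A(g)+Cm/H.$$

*Proof.* Put $\kappa_0=HD^{1/3}$ and $\Pi_i=\Pi_i^{\kappa_0}$. We treat $W^{\kappa_0}$ and $W-W^{\kappa_0}$ separately.

**Step 1: Large eigenvalues.** Let $W'$ be a $\kappa$-piece with $\kappa=2^j\kappa_0\le D$, and take $\xi,\Sigma$ from Lemma 9. For $a\le1$, Fact 4 gives
$$A(g)\ge a^2g_2[\Sigma]+a^3\kappa\langle T,W'\rangle/\sqrt D-Ca^4m.\tag{5}$$

Let $\xi'$ be a centered Gaussian vector with unit variances and covariances $-\Sigma_{uv}/(2\kappa)$ for $u\ne v$. It exists because $\Sigma\preceq2\kappa I$. For nonempty $S$,
$$\mathbb E\prod_{v\in S}\sin\xi'_v=(2\mathrm i)^{-|S|}\sum_{\sigma\in\{\pm1\}^S}\Big(\prod_v\sigma_v\Big)\exp\Big(-\frac{|S|}2+\sum_{u<v}\frac{\sigma_u\sigma_v\Sigma_{uv}}{2\kappa}\Big).$$
Expand to first order in the covariances. The result is $-\Sigma_{uv}/(2e\kappa)+O(\kappa^{-2})$ if $S=\{u,v\}$, and $O(\kappa^{-2})$ otherwise. So the point $\sin\xi'$ shows that
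$$A(g)\ge-g_2[\Sigma]/(2e\kappa)-Cm/\kappa^2.\tag{6}$$

If $a^2\kappa\ge1$, eliminating $g_2[\Sigma]$ from (5) and (6) gives
$$\langle T,W'\rangle\le C\sqrt D\,\big(A(g)/a+am/\kappa\big).$$
Take $a=2^{j/4}\kappa_0^{-1/2}$. Then $a^2\kappa\ge1$, and $a\le1$ because $2^j\le D/\kappa_0\le\kappa_0^2$. Both terms decrease geometrically in $j$. Summing with (3),
$$\langle T,W^{\kappa_0}\rangle\le C\sqrt H\,D^{2/3}A(g)+CH^{-3/2}m.$$

**Step 2: Small eigenvalues.** The tensor $W-W^{\kappa_0}$ is the sum of the images of $W$ under
$$(I-\Pi_1)\otimes I\otimes I,\qquad\Pi_1\otimes(I-\Pi_2)\otimes I,\qquad\Pi_1\otimes\Pi_2\otimes(I-\Pi_3).$$
Let $W'$ be one of these three images.

We claim that its fibers have squared norm $O(\Delta)$. The tensor $W'$ is a difference of two tensors, each obtained by applying some of the $\Pi_i$ to $W$. So it suffices to bound a fiber of such a tensor. If neither fixed position is projected, the hypothesis gives the bound. If a fixed position is projected, the fiber is a row of some $\Pi_i$ multiplied by a slice of a projection of $W$. The row has norm at most $\kappa_0^{-1/2}$, and by (2) the slice has norm at most $\sqrt D$. The squared norm of the fiber is then at most $D/\kappa_0\le\Delta$. This proves the claim.

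Reorder the positions so that the one carrying $I-\Pi_i$ comes first. Apply Lemma 6 to $Y=\delta\eta^4W'$, where $\delta=H^{-2}$. By the claim, all products $Y_aY_b$ are $O(\delta^2\eta^8\Delta)=O(\delta^2\eta^4)$. The same bound holds for the entries of contractions with one paired position.

The only other nonzero contraction is the off-diagonal part of $\delta^2\eta^8W'_{(1)}W_{(1)}'^\top$. By (2), the slices of $Y$ have norm at most $\delta\eta$, and its flattening along the first position has norm at most $\delta\eta^4\sqrt{D\kappa_0}=\delta\sqrt H$. By Lemma 7, this contraction contributes at most $C\delta^2HM(g)$ in absolute value. Hence
$$3A(g)\ge\delta\eta^4\langle T,W'\rangle-C\delta^2\eta^4m-C\delta^2HM(g).$$
Lemma 8 gives $M(g)\le C(A(g)+\eta^4m)$. Rearranging, we get $\langle T,W'\rangle\le CH^2D^{2/3}A(g)+Cm/H$. Together with Step 1, this proves the lemma. ∎

Now suppose that Type III has weight at least $\varepsilon'm$. Two distinct cuts divide a term into at least three nonempty parts. By $(\star)$, every Type III term thus contains a *good triple*: three variables each of whose pairs has $d<\Delta$.

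Partition the variables uniformly at random into $V_0,V_1,V_2,V_3$. Give the variables in $V_0$ uniform signs $y$, and let $g$ be the resulting restriction of $f$. Then $g$ has weight at most $m$, and $\mathbb Eg(0)=0$. Our random point for $f$ consists of $y$ together with the best sampled point for $g$. So $A(f)\ge\mathbb EA(g)$.

For a good triple $(u,v,w)\in V_1\times V_2\times V_3$, let $\alpha_{uvw}$ be the weight of the terms $S$ with $S\setminus V_0=\{u,v,w\}$. For other triples, put $\alpha_{uvw}=0$. Then $\mathbb E\sum\alpha_{uvw}\ge4^{-k}\varepsilon'm$. Define
$$W_{uvw}=\sqrt{\alpha_{uvw}}\,\operatorname{sgn}T_{uvw}.$$
The $\alpha_{uvw}$ are nonnegative integers. They sum to at most $D$ on each slice and to at most $\Delta$ on each fiber. So $W$ satisfies the hypotheses of Lemma 11.

Since $f$ has integer coefficients, $\mathbb E_yT_{uvw}^2\ge\alpha_{uvw}$. Hypercontractivity gives $\mathbb E_y|T_{uvw}|\ge c\sqrt{\alpha_{uvw}}$. Taking expectations in Lemma 11,
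$$cm\le\mathbb E\langle T,W\rangle\le CH^2\gamma m+Cm/H.$$
This is a contradiction when $H$ is large and $\gamma$ is small enough.

### 6.4 Almost all terms of Type II

In the remaining case, the terms that are not of Type II have weight at most $3\varepsilon'm$. Introduce a variable $\varphi_I$ for each core $I$, and define
$$B(\varphi)=\sum_{\{I,J\}\text{ disjoint cores}}\hat f(I\cup J)\,\varphi_I\varphi_J.$$
Each term of $f$ appears at most $2^k$ times in this sum. A Type II term appears exactly once, because by $(\star)$ no core inside it meets both sides of its heavy cut. Setting $\varphi_I^*=(x^*)^I$, we obtain
$$B(\varphi^*)\ge f(x^*)-(2L)^k\cdot3\varepsilon'm\ge\varepsilon m/2.$$
By Fact 5, we can sample $\varphi$ with coordinates in $[-1,1]$ and $\mathbb EB(\varphi)\ge cm$.

Choose one ordering $a$ of each core $I$, and put $Y_a=\delta\eta^2\varphi_I$. Each variable lies in at most $2^kD/\Delta\le2^k\eta^{-2}$ cores. This bounds the number of nonzero entries in each slice, and in each row and column of each flattening. Hence every tensor of $Y$ has $\|\cdot\|_*\le C\delta$.

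Apply Lemma 6. The sum over disjoint pairs in (1), with its factor $\frac12$, equals $\delta^2\eta^4B(\varphi)$. By Lemma 7, the linear term and the contractions together contribute $O(\delta M(f))$. Averaging over $\varphi$ and using (4),
$$3A(f)\ge\big(c\delta^2-C\delta^4-C\delta\sqrt\gamma\big)\eta^4m.$$
Again this is a contradiction when $\delta$, and then $\gamma$, are small enough.

All cases are now excluded, so $A(f)>\gamma D^{-2/3}m$ for some constant $\gamma>0$. By Section 2.2, this proves Theorem 3. ∎
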